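\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=450pt,totalheight=650pt]{geometry}
\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}\newcommand{\T}{\mathbb{T}}
\newcommand{\fg}{\mathfrak{g}}\newcommand{\fk}{\mathfrak{k}}\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fj}{\mathfrak{j}}\newcommand{\fm}{\mathfrak{m}}\newcommand{\fl}{\mathfrak{l}}
\newcommand{\sA}{\mathcal{A}}\newcommand{\sX}{\mathcal{X}}\newcommand{\sT}{\mathcal{T}}
\newcommand{\Gh}{\widehat{G}}\newcommand{\gh}{\widehat{\fg}}
\newcommand{\Ad}{\operatorname{Ad}}\newcommand{\ad}{\operatorname{ad}}
\newcommand{\avg}{\frac1N\int_N^{2N}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
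\title{Polynomial ergodic averages on amenable Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the almost everywhere convergence of the averages
\[
\frac1T\int_0^T f\big(e^{p_1(t)X_1}\cdots e^{p_m(t)X_m}x\big)\,dt,
\]
where a connected Lie group $G$ acts on a $\sigma$-finite measure space preserving the measure, the $X_i$ lie in the Lie algebra of $G$, and the $p_i$ are real polynomials. For nilpotent $G$ these averages are controlled by the maximal theorems of Christ and of Ricci and Stein. In discrete time, Bergelson and Leibman showed that convergence breaks down in every finitely generated solvable group of exponential growth. We prove that in continuous time the maximal inequality and the pointwise ergodic theorem hold on $L^p$, $1<p<\infty$, for every amenable $G$, and so for every solvable or compact $G$. No further condition is placed on the flows, the polynomials, or the action.
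\end{abstract}

\tableofcontents

\section{Introduction}
In this paper we prove a pointwise ergodic theorem for polynomial averages of flows which need not generate a nilpotent group. Let $G$ be a connected Lie group acting measurably on a standard $\sigma$-finite measure space $\sX$, preserving the measure. Given $X_1,\dots,X_m$ in the Lie algebra $\fg$ and real polynomials $p_1,\dots,p_m$, we consider
\begin{equation}\label{EqAvg}
\mathbf A_Tf(x)=\frac1T\int_0^T f\big(e^{p_1(t)X_1}\cdots e^{p_m(t)X_m}x\big)\,dt .
\end{equation}
When $G$ is abelian, the $L^p$ theory of \eqref{EqAvg} follows by transference from that of maximal functions along curves, developed by Stein and Wainger \cite{SW}. When $G$ is nilpotent, it follows from the work of Christ \cite{Chr} and of Ricci and Stein \cite{RS}. These arguments lift the curve to one which is homogeneous under a family of dilations.

In discrete time, the pointwise theorem is due to Bourgain \cite{Bou} for one transformation and to Ionescu, Magyar, Mirek, and Szarek \cite{IMMS} for nilpotent groups of step two. Song \cite{Song} has recently obtained it for every step; the same result is announced in \cite{Ann}. Among solvable groups the discrete theory can go no further. Bergelson and Leibman \cite{BL} proved that every finitely generated solvable group of exponential growth has a probability preserving action, and elements $a,b$, for which the averages of $f(a^nb^nx)$ fail to converge even weakly. For finitely generated solvable groups, therefore, convergence in all actions characterizes the virtually nilpotent ones; see \cite[Theorem 1.4]{Liu}.

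This leaves the question of whether nilpotency is needed in continuous time. Austin \cite[\S10.1]{Aus} raised it for the norm convergence of multiple averages, pointing to Shah's theorem \cite{Shah} on polynomial trajectories in homogeneous spaces. Our goal is to answer it for the pointwise convergence of \eqref{EqAvg}, for all amenable groups. Two phenomena absent from the nilpotent theory must be faced: the curve may grow exponentially, and it may oscillate quasi-periodically with arbitrary frequencies. In neither case is it homogeneous under dilations.

The paper is arranged as follows. Section \ref{SecSpecial} describes these phenomena in a special case. Sections \ref{SecCurves} and \ref{SecResults} define a class of model curves and state the results, and Section \ref{SecOutline} outlines the proof. Sections \ref{SecExp} and \ref{SecCurvesII} contain the facts we need about exponential polynomials and model curves. Section \ref{SecGen} proves a general $L^2$ theorem, which is applied in Section \ref{SecEst}. Sections \ref{SecMax} and \ref{SecProof} pass from these estimates to the main theorem. Examples are given in Section \ref{SecEx}.

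\subsection{Informal statement of the main result}
A connected Lie group is amenable when its Lie algebra, modulo the radical, is compact. This class contains the solvable groups, the compact groups, and the Euclidean motion groups.

\begin{thm}
If $G$ is amenable, then the averages \eqref{EqAvg} converge almost everywhere, as $T\to\infty$, for every $f\in L^p(\sX)$, $1<p<\infty$.
\end{thm}

The full statement, which includes a maximal inequality, is Theorem \ref{ThmMain}.

\section{A special case}\label{SecSpecial}
Conjugating translations of $\R^n$ by linear flows run at polynomial times produces curves such as
\[
\gamma(t)=(t,\ e^t,\ t\cos t^2,\ \cos t,\ \cos\alpha t).
\]
Consider the multiplier $\avg e^{i\xi\cdot\gamma(t)}dt$. The oscillating and exponential coordinates behave in three different ways.

The coordinate $e^t$ has no single scale on $[N,2N]$. However, for fixed $\xi_2$, the times at which $N^{-C}\le|\xi_2|e^t\le N^C$ form a set of measure $O(\log N)$. An oscillatory integral estimate which loses any power of $N$ is therefore enough.

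The coordinate $t\cos t^2$ has scale $N$. Here we need the sharp bound $(N|\xi_3|)^{-\epsilon}$, after which Littlewood--Paley theory applies.

The last two coordinates have scale $1$ for every $N$, and they resonate with the first: the multiplier need not be small when $\xi_1\in\mathbb Z+\alpha\mathbb Z$. This set may be dense, and $\alpha$ may be a Liouville number. We deal with this by counting the scales $N$ at which the orbit $(t,\alpha t)\in\T^2$ becomes appreciably denser.

The proof in general follows this division, with $T^*T$ estimates in place of the Fourier transform.

\section{Curves}\label{SecCurves}
A \emph{monomial} is a nonzero function $t^ae^{R(t)}\cos\varphi(t)$ or $t^ae^{R(t)}\sin\varphi(t)$. Here $a\ge0$ is an integer, $R$ and $\varphi$ are real polynomials vanishing at $0$, and $\varphi$ is zero or has positive leading coefficient. We call $a$, $R$, $\varphi$ the \emph{power}, \emph{exponent}, and \emph{phase}. Monomials are linearly independent. Their span, the \emph{exponential polynomials}, is closed under products and derivatives. A \emph{trigonometric sum} is a combination of monomials with $a=0$ and $R=0$.

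\begin{defn}\label{DefModel}
A \emph{model} consists of integers $\kappa,s\ge1$ and the following data.
\begin{enumerate}
\item The group $D=\R^\kappa$, with basis $D_1,\dots,D_\kappa$ and curve $d(t)=\exp\sum_a t^aD_a$.
\item A compact simply connected group $K$ and a curve $k(t)=k^\sharp(\theta(t))$. Here $k^\sharp:\T^r\to K$ is smooth, and $\theta$ has polynomial coordinates vanishing at $0$. The entries of $\Ad k(t)$ are trigonometric sums, and the values of $k^{-1}k'$ generate $\fk$. We put $L=D\times K$ and $l(t)=d(t)k(t)$.
\item A finite ordered list of \emph{letters} $\beta=(V_\beta,Y_\beta,w_\beta)$. Here $V_\beta$ is an irreducible real $L$-module, $Y_\beta\in V_\beta$, and $w_\beta$ is a monomial with power $a_\beta$, exponent $R_\beta$, and phase $\varphi_\beta$. On $V_\beta$, $l(t)$ acts as $e^{\sigma_\beta(t)}$ times an orthogonal matrix whose entries are trigonometric sums, $\sigma_\beta$ being a real polynomial vanishing at $0$.
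\end{enumerate}
The list begins with the \emph{core letters} $(\R,Y_a,t^a)$, $1\le a\le\kappa$, on which $L$ acts trivially. The letters with $R_\beta\ne0$ come last. All the $a_\beta$, and the degrees of all the polynomials above, are at most $\kappa$. We include the $\varphi_\beta$ among the coordinates of $\theta$. Finally we require:
\begin{itemize}
\item[(I)] If $V$ is an irreducible $L$-module, $\xi_\beta:V_\beta\to V$ are $L$-maps, $v,v'\in V$, and $\sum_\beta w_\beta(t)\xi_\beta Y_\beta=v+l(t)^{-1}v'$ for all $t$, then every $\xi_\beta$ is zero.
\end{itemize}
\end{defn}

Let $\fu$ be the free nilpotent Lie algebra of step $s$ on $\bigoplus V_\beta$, with simply connected group $U$, and let $\Gh=L\ltimes U$. The \emph{model curve} is
\begin{equation}\label{EqModel}
\gamma(t)=l(t)\,n(t),\qquad n(t)=\prod_\beta\exp\big(w_\beta(t)Y_\beta\big).
\end{equation}
Write $W=\gamma^{-1}\gamma'$ and $H_a=D_a+Y_a$, and let $V'$ be the sum of the non-core $V_\beta$. Put
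\[
\fg_\gamma=\operatorname{span}\{H_a\}\oplus\fk\oplus V'\oplus[\fu,\fu].
\]
This is an ideal with abelian quotient $\R^\kappa$. The corresponding subgroup $G_\gamma$ is closed and simply connected, and it contains $\gamma$. Deleting non-core letters gives another model, whose groups are subgroups of $\Gh$ and $G_\gamma$. Multiplying each $V_\beta$ by a nonzero scalar, and fixing $L$, defines an automorphism of $\Gh$.

\section{Statement of results}\label{SecResults}
\begin{thm}\label{ThmMain}
Let $G$ be a connected amenable Lie group and $1<p<\infty$. For every $f\in L^p(\sX)$,
\[
\Big\|\sup_{T\ge1}|\mathbf A_Tf|\Big\|_p\le C\|f\|_p,
\]
and $\mathbf A_Tf$ converges almost everywhere and in $L^p$ as $T\to\infty$. The constant $C$ depends on $G$, $p$, the $X_i$, and the $p_i$, but not on the action.
\end{thm}

For an action on $\sX$ write $\pi(g)f(x)=f(g^{-1}x)$, and for a curve $\gamma$ write $A_N=\avg\pi(\gamma(t))\,dt$. We call $\gamma$ \emph{good} if, for every action and every $1<p<\infty$, the operator $f\mapsto\sup_{N\ge1}A_N|f|$ is bounded on $L^p$, uniformly in the action, and $A_Nf$ converges almost everywhere as $N\to\infty$ for all $f\in L^p$.

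\begin{thm}\label{ThmModel}
Every model curve is a good curve in $G_\gamma$.
\end{thm}

\begin{prop}\label{PropLift}
If $G$ is connected and amenable, there are a model, a homomorphism $\Phi:G_\gamma\to G$, and $g\in G$ such that $e^{p_1(t)X_1}\cdots e^{p_m(t)X_m}=g\,\Phi(\gamma(t))$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{ThmMain}, given Theorem \ref{ThmModel} and Proposition \ref{PropLift}]
The inverse of the curve in \eqref{EqAvg} has the same form, so Proposition \ref{PropLift} applies to it. Let $G_\gamma$ act through $\Phi$. Then $\mathbf A_T=\pi(g)\sum_{i\ge1}2^{-i}A_{T/2^i}$. In this sum, the terms with $T/2^i<1$ contribute at most $T^{-1}\int_0^2\pi(\gamma(t))|f|\,dt$. The maximal inequality and almost everywhere convergence follow, and dominated convergence gives convergence in $L^p$.
\end{proof}

\begin{rmk}
We make no claim about $p=1$, about non-amenable groups, or about averages of products of several functions.
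\end{rmk}

\section{Basic notation}
The constants $C,\epsilon>0$ may change from line to line and may depend on the model and on $p$. The parameter $N$ is always large. We write $|g|$ for the distance from $g$ to the identity in a fixed left invariant metric.

We identify a group element with its unit point mass and write convolution of measures as a product. For a finite measure $\omega$, $\|\omega\|_1$ is its total variation and $\|\omega\|\le\|\omega\|_1$ is its norm as a convolution operator on $L^2$ of the group. The norm $\|\omega\|$ is unchanged by automorphisms. Our groups are amenable. Hence, if $\omega$ is supported in a closed subgroup, $\|\omega\|$ may be computed in that subgroup, and $\|\pi(\omega)\|\le\|\omega\|$ for each of its unitary representations $\pi$. Put
\[
\rho_\omega(g)=\|\omega g-\omega\|,\qquad\text{so that}\qquad\rho_\omega(gh)\le\rho_\omega(g)+\rho_\omega(h).
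\]
Let $\mu_N$ be the distribution of $\gamma(t)$ for $t$ uniform in $[N,2N]$, so that $A_N=\pi(\mu_N)$. We cut $[N,2N]$ into equal intervals $J=[t_J,t_J+|J|]$ with $N^{-\kappa}\le|J|\le2N^{-\kappa}$. These are the \emph{windows}, and $\mu_J$ is the distribution of $\gamma$ on $J$.

We use the maximal and pointwise theorems of Birkhoff and Wiener for a single flow, at large and at small times. We also use the following two facts. Let $E$ be a simply connected nilpotent group with dilations $\delta_r$, acting on $\sX$, and let $1<p<\infty$. The maximal operator over the dilates of a compact neighborhood of the identity is bounded on $L^p(\sX)$. For $\psi\in C_0^\infty(E)$ of mean zero, so is the square function $(\sum_{j\in\mathbb Z}|\pi(\delta_{2^j*}\psi)f|^2)^{1/2}$. Both are classical on $E$ itself \cite{FS} and pass to $\sX$ by transference \cite{CW}.

To prove that a curve is good it suffices to check two things. The first is the maximal inequality for $N=2^j$, $j$ large. The second is that, for a dense set of bounded $f$ and each $c\in[1,2)$, $A_{c2^j}f$ converges almost everywhere to a limit independent of $c$. This is enough because $A_N|f|\lesssim A_{2^j}|f|+A_{2^{j+1}}|f|$ for $2^j\le N\le2^{j+1}$, and $|A_Nf-A_{N'}f|\lesssim|N/N'-1|\,\|f\|_\infty$.

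\section{Informal outline of the proof}\label{SecOutline}
The basic estimates say that $\rho_{\mu_N}(g)$ is small for $g$ in a suitable neighborhood of the identity of a subgroup. They all come from Theorem \ref{ThmGen}. Its proof takes a high power of $T^*T$ and integrates by parts using a Jacobian, as in \cite{Chr,RS,CNSW}. The Jacobian is measured in a norm built from the logarithmic derivative of the curve and its brackets, so that the constants survive when this norm degenerates. This normalization is a version, for groups, of the scaling technique of Street \cite{Str}.

With these estimates we delete letters from \eqref{EqModel} in three stages. We first delete those with $R_\beta\neq0$, then those with $\sigma_\beta\ne0$, and then the non-core letters with $a_\beta\ge1$. At each stage the deleted factors are absorbed by a classical maximal operator, and the error is summable or square summable over dyadic $N$. What remains is a polynomial curve in a nilpotent group times a bounded quasi-periodic curve. It is treated in Proposition \ref{PropBounded}, which plays the part taken in the discrete theory by the multi-frequency inequality of \cite{Bou}.

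\section{Exponential polynomials}\label{SecExp}
Let $0<\ell\le1\le\Lambda$, and fix $\epsilon_0>0$. We say that real $C^1$ functions $m_1,\dots,m_q$ on an interval of length one are \emph{$(\ell,\Lambda)$-regular} if $|m_i|+\ell|m_i'|\le\Lambda$ and
\begin{equation}\label{EqSub}
\Big|\Big\{u:\Big|\sum c_im_i(u)\Big|\le\eta|c|\Big\}\Big|\le\Lambda\eta^{\epsilon_0}\qquad(c\ne0,\ \eta>0).
\end{equation}

\begin{lemma}\label{LemReg}
Let $m_1,\dots,m_q$ be distinct monomials with powers $a_i$ and exponents $R_i$, all exponents and phases having degree at most $\kappa$. For some $\epsilon_0>0$ the following hold.
\begin{enumerate}
\item[(a)] For each window $J$, the functions $m_i^J(u)=e^{-R_i(t_J)}m_i(t_J+|J|u)$ are $(1,N^C)$-regular on $[0,1]$.
\item[(b)] If all $R_i=0$ and the phases have degree at most $\nu$, the functions $m_i^N(u)=N^{-a_i}m_i(Nu)$ are $(N^{-\nu},C)$-regular on $[1,2]$.
\end{enumerate}
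\end{lemma}

For linear phases, (b) is a form of the Tur\'an--Nazarov inequality \cite{Naz}.

\begin{proof}
Only \eqref{EqSub} needs proof. We prove it for complex combinations $F$, with $|c|=1$, of $q$ distinct functions $t^ae^{P(t)}$, normalized in the same way. We use the standard fact that if a real function has $n$th derivative at least $\lambda$ in modulus on an interval, $n\ge1$, then it is at most $\eta$ in modulus on a set of measure $O((\eta/\lambda)^{1/n})$.

(a) The Wronskian of the functions $t^ae^P$ is $e^{\sum P}$ times a nonzero polynomial. By Cramer's rule, $\max_{n<q}|F^{(n)}|\ge N^{-C}$ at every point of $J$. The derivatives of order at most $q$ are $O(N^C)$. Cut $J$ into $N^C$ intervals, on each of which the real or imaginary part of one derivative stays above $N^{-C}$ in modulus. This gives the bound $N^C\eta^{1/q}$.

(b) We induct on $\nu$. For $\nu=0$, $F$ is a polynomial. For $\nu\ge1$, group the terms by the coefficient $\lambda$ of $t^\nu$ in the phase, and write $F=\sum_\lambda e^{i\lambda(Nu)^\nu}F_\lambda(u)$. With $\partial=N^{-\nu}d/du$,
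\[
\partial^nF=\sum_\lambda(i\nu\lambda u^{\nu-1})^ne^{i\lambda(Nu)^\nu}F_\lambda+O(1/N),\qquad n\le q .
\]
Inverting a Vandermonde matrix, we get $\max_{n<q}|\partial^nF|\ge C^{-1}\max_\lambda|F_\lambda|-C/N$. By induction, $\max_\lambda|F_\lambda|\ge\zeta$ outside a set of measure $O(\zeta^\epsilon)$.

Suppose $\zeta\ge C'/N$ with $C'$ large, and cut $[1,2]$ into intervals whose length is a small multiple of $\zeta N^{-\nu}$. On any of these which is not contained in the exceptional set, the real or imaginary part of one $\partial^nF$, $n<q$, stays $\gtrsim\zeta$ in modulus. Hence
\[
|\{|F|\le\eta\}|\lesssim\zeta^\epsilon+\zeta^{-1}(\eta/\zeta)^{1/q}.
\]
Taking $\zeta=\eta^{1/(2q+2)}$ proves \eqref{EqSub} for $\eta\ge(C'/N)^{2q+2}$. For smaller $\eta$ the measure is $O(N^{-\epsilon})$ by monotonicity, and it is $O(N^C\eta^{1/q})$ by (a). A weighted geometric mean of these two bounds gives \eqref{EqSub}.
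\end{proof}

\begin{rmk}\label{RmkGrowth}
By (b), a combination of monomials with exponent $0$ is $O(t^b)$ as $t\to\infty$ only if all its powers are at most $b$. In particular, a trigonometric sum whose derivative is $O(t^{\nu-1})$ has phases of degree at most $\nu$.
\end{rmk}

\begin{lemma}\label{LemBand}
Let $Z$ be a self-adjoint operator, $T_t$ contractions, $S$ a nonconstant real polynomial, and $b_t$ functions with
\[
|b_t(\xi)|\lesssim\min\big\{1,\ N^Ce^{S(t)}|\xi|,\ N^C(e^{S(t)}|\xi|)^{-1}\big\}.
\]
Then $\avg T_t\,b_t(Z)\,dt$ and $\avg b_t(Z)\,T_t\,dt$ have norm $O(N^{-1/3})$.
\end{lemma}
\begin{proof}
Since $|S'|\gtrsim1$ on $[N,2N]$, we have $\int_N^{2N}|b_t(\xi)|^2dt\lesssim\log N$ for all $\xi$. The first bound follows from Cauchy--Schwarz and the spectral theorem. The second follows by taking adjoints.
\end{proof}

\section{Curves revisited}\label{SecCurvesII}
\begin{lemma}\label{LemGen}
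The values of $W$ generate $\fg_\gamma$. The associative algebra $\sA$ generated by the operators $\Ad(\gamma(t')^{-1}\gamma(t))$ on $\gh$ contains $\ad\gh$.
\end{lemma}
\begin{proof}
Let $\fm\subseteq\fg_\gamma$ be the subalgebra generated by the values of $W$. We first work modulo $[\fu,\fu]$, where $\fg_\gamma$ becomes $\fl\ltimes V'$ with $\fl=\operatorname{span}\{H_a\}\oplus\fk$. In this quotient
\[
W=W_\fl+Z'+W_\fl Z,\qquad W_\fl=\sum_a at^{a-1}H_a+k^{-1}k',\qquad Z=\sum_{\beta\text{ non-core}}w_\beta Y_\beta .
\]
The values of $W_\fl$ generate $\fl$, so the image of $\fm$ meets $V'$ in a submodule. Suppose this submodule is proper. Then it is annihilated by a nonzero $L$-map $\xi:V'\to V$ with $V$ irreducible. The image of $\fm$ in $\fl\ltimes V$ is the graph of a cocycle $c:\fl\to V$, and $(\xi Z)'+W_\fl\,\xi Z=c(W_\fl)$.

If $V$ is nontrivial, then $H^1(\fl,V)=0$ because $\fl$ is reductive. Thus $c(X)=Xv$ for some $v$, and so $\xi Z=v+l(t)^{-1}v'$. If $V$ is trivial, then $c(\fk)=0$, and $\xi Z$ is a polynomial of degree at most $\kappa$. Both conclusions contradict (I). Hence $\fm+[\fu,\fu]=\fg_\gamma$.

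Choose $\widetilde H_a\in\fm$ congruent to $H_a$ modulo $[\fu,\fu]$. Conjugating by elements of $\exp[\fu,\fu]$, we may remove successively the components of $\widetilde H_a$ in the range of $\ad D_a$. This shows that the nilpotent part of $\ad\widetilde H_a$ is $\ad Z_a$, where $Z_a\in Y_a+[\fu,\fu]$. It is a polynomial in $\ad\widetilde H_a$ without constant term, so $Z_a$ normalizes $\fm$. The $Z_a$ and $\fm\cap\fu$ generate $\fu$, so $\fu$ normalizes $\fm$. Then $[\widetilde H_a,\fu]\subseteq\fm$, and therefore $[Z_a,\fu]\subseteq\fm$. Thus $\fu/(\fm\cap\fu)$ is generated by central elements. It follows that $[\fu,\fu]\subseteq\fm$, and so $\fm=\fg_\gamma$.

Differentiating in $t$ shows that $\sA$ contains each $\ad W(t)$, and hence $\ad\fg_\gamma$. It also contains $\ad Y_a$, the nilpotent part of $\ad H_a$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropLift}]
By Ado's theorem we may regard $\fg$ as an algebra of matrices. Let $\gamma_0$ be the given product, formed with matrix exponentials. The algebraic hull of $\fg$ has the form $(\mathfrak t\oplus\fk_0)\ltimes\fu_0$ (see \cite{Mos}). Here $\fu_0$ consists of nilpotent matrices, $\mathfrak t$ is an abelian algebra of semisimple matrices commuting with $\fk_0$, and $\fk_0$ is semisimple. By amenability, $\fk_0$ is compact. Accordingly
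\[
\gamma_0(t)=e^{P(t)}k_0(t)u_0(t),
\]
where $P$ is a polynomial in $\mathfrak t$, $k_0$ is a product of one-parameter subgroups of $\exp\fk_0$ at polynomial times, and $u_0(t)\in\exp\fu_0$. The entries of all these factors and of their inverses are exponential polynomials.

\emph{The reductive part.} The values of $k_0^{-1}k_0'$ generate a subalgebra $\mathfrak z\oplus\fk$ of $\fk_0$, with $\mathfrak z$ its center and $\fk$ semisimple. Write $k_0(t)=k_0(0)e^{Q(t)}k_1(t)$, with $Q(t)\in\mathfrak z$, $Q(0)=0$, and $k_1(t)$ in the compact group $K_1=\exp\fk$.

Consider a joint complex eigenspace of $\mathfrak z$, with eigenvalue $\lambda$ and dimension $n$. On it, $k_0(0)^{-1}k_0(t)$ has determinant $e^{n\lambda(Q(t))}$. This function and its reciprocal are exponential polynomials, so it extends to an entire function of finite order without zeros. By Hadamard's theorem, $Q$ is a polynomial.

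Consequently the entries of $k_1$ are trigonometric sums, and $k_1(t)$ is a smooth function of a polynomial curve $\theta(t)$ in a torus, with $\theta(0)=0$. By Weyl's theorem the closure of this curve is a subtorus, which is mapped into $K_1$. After passing to a finite cover of the subtorus, the map lifts to the universal cover $K$ of $K_1$. This defines $k(t)$. Sending $D_a$ to the coefficient of $t^a$ in $P+Q$ gives a matrix representation of $L$ in which $\gamma_0(t)=g_1l(t)u_0(t)$, with $g_1$ constant. The $L$-module $\fu_0$ is semisimple.

\emph{The letters.} Let $V$ be the trivial module or an irreducible constituent of $\fu_0$. The $V$-valued exponential polynomials form a vector space over the division algebra $\operatorname{End}_L(V)$, spanned by the functions $wY$ with $w$ a monomial and $Y\in V$. From these functions choose a basis modulo the subspace $\{v+l(t)^{-1}v'\}$. For $V=\R$ take all monomials other than $1$. Any finite set of the resulting letters satisfies (I). Every exponential polynomial with values in a submodule $\fu_1\subseteq\fu_0$ can be written as
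\begin{equation}\label{EqDecomp}
Z^0+l(t)^{-1}Z^1+\sum_\beta w_\beta(t)\,\zeta_\beta Y_\beta,\qquad Z^0,Z^1\in\fu_1,\quad\zeta_\beta\in\operatorname{Hom}_L(V_\beta,\fu_1).
\end{equation}
Suppose that
\[
\gamma_0(t)=g_1\,l(t)\prod_\beta\exp\big(w_\beta(t)\,\xi_\beta Y_\beta\big)\,g_0\,\exp Z(t),
\]
with the letters in the required order, $g_0\in\exp\fu_0$, and $Z(t)$ in the $j$th term of the lower central series of $\fu_0$. For $j=1$ this holds trivially. Decompose $Z$ as in \eqref{EqDecomp}, and replace $g_0$ by $g_0e^{Z^0}$, $g_1$ by $g_1e^{Z^1}$, and $\xi_\beta$ by $\xi_\beta+\zeta_\beta$, adding letters as needed. The same identity then holds with $j+1$ in place of $j$. After finitely many steps $Z=0$. We now enlarge $\kappa$, letting the new $D_a$ act trivially and giving the missing core letters $\xi_\beta=0$.

For $s$ large the $\xi_\beta$ extend to a homomorphism $\Phi_0$ on $\Gh$, and $\gamma_0=g_1\Phi_0(\gamma)g_0$. Thus $\Ad(g_0^{-1})\,d\Phi_0$ takes $W(t)$ to $\gamma_0^{-1}\gamma_0'\in\fg$. By Lemma \ref{LemGen} it maps $\fg_\gamma$ into $\fg$, and so it integrates to a homomorphism $\Phi:G_\gamma\to G$. The curve $\Phi(\gamma)$ has the same logarithmic derivative as the given curve, so the two differ by a constant left factor.
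\end{proof}

\section{A general $L^2$ theorem}\label{SecGen}
Fix a Lie group $G$, a number $\epsilon_0>0$, and endomorphisms $B_{ij}$ of $\fg$, $1\le i,j\le q$. Let $\sA$ be the algebra they generate, with an operator norm. Let $\gamma$ be a smooth curve in $G$ on an interval of length one, and let $\mu$ be its distribution. Suppose there are $(\ell,\Lambda)$-regular functions $m_i$ and vectors $W_i\in\fg$ such that
\begin{equation}\label{EqHyp}
\Ad\big(\gamma(t')^{-1}\gamma(t)\big)=\sum_{i,j}m_i(t')m_j(t)B_{ij},\qquad\ell\,\gamma(t)^{-1}\gamma'(t)=\sum_im_i(t)W_i .
\end{equation}
Let $\Omega$ be the convex hull of $\{BW_i:B\in\sA,\ |B|\le1,\ 1\le i\le q\}$.

\begin{thm}\label{ThmGen}
For $Y\in\Omega$ and $u\in\R$ we have $\rho_\mu(\exp uY)\le C\Lambda^C|u|^\epsilon$. The constants $C$ and $\epsilon$ depend only on $G$, $\epsilon_0$, and the $B_{ij}$.
\end{thm}

No bound on the $W_i$, from above or below, is assumed.

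\begin{proof}
Let $F$ be the span of $\Omega$ and $n=\dim F$; we may assume $n\ge1$. By John's theorem, $F$ has a Euclidean norm whose unit ball is comparable to $\Omega$. Each $B\in\sA$ acts on $F$ with norm $O(|B|)$. Taking $t'=t$ in \eqref{EqHyp} shows that the identity lies in the span of the $B_{ij}$. Hence, for some $M_0$, the products of exactly $M_0$ of the $B_{ij}$ span $\sA$.

Put $M=n(M_0+1)$ and
\[
\Gamma=\gamma(t_1')^{-1}\gamma(t_1)\cdots\gamma(t_M')^{-1}\gamma(t_M).
\]
The distribution of $\Gamma$ is $(\mu^*\mu)^M$. Its logarithmic derivatives are
\[
c_h=\ell\,\Gamma^{-1}\partial_{t_h}\Gamma=\Ad\big(\gamma(t_M)^{-1}\gamma(t'_M)\big)\cdots\Ad\big(\gamma(t_{h+1})^{-1}\gamma(t'_{h+1})\big)\sum_im_i(t_h)W_i .
\]
They lie in $F$, and both $c_h$ and $\ell\,\partial_{t_j}c_h$ are $O(\Lambda^C)$ in the norm of $F$.

Divide the indices into $n$ consecutive blocks of length $M_0+1$, numbered from the right. Let $e_b=c_h$, where $h$ is the least index in block $b$. Fix the variables of the blocks before $b$. This fixes $e_1,\dots,e_{b-1}$, and we choose a unit functional $\xi$ on $F$ which vanishes on them. Now $\xi(e_b)$ is a linear combination of products $m_{i_1}(u_1)\cdots m_{i_{2M_0+1}}(u_{2M_0+1})$ in distinct variables of block $b$. The coefficients are the numbers
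\[
\xi\big(S\,B_{i_1j_1}\cdots B_{i_{M_0}j_{M_0}}W_i\big),
\]
where $S$ is the contribution of the earlier blocks. Both $S$ and $S^{-1}$ have norm $O(\Lambda^C)$ on $F$. By the choice of $M_0$ and the definition of $\Omega$, one of the coefficients is therefore $\gtrsim\Lambda^{-C}$ in modulus. Applying \eqref{EqSub} one variable at a time, we find that $|\xi(e_b)|\ge\eta$ outside a set of measure $O(\Lambda^C\eta^\epsilon)$.

Let $\mathbf E$ be the matrix with columns $e_1,\dots,e_n$. We have shown that $|\det\mathbf E|\ge\eta^n$ outside a set of measure $O(\Lambda^C\eta^\epsilon)$. Let $\psi$ be a smooth cutoff to the set where $|\det\mathbf E|\ge\eta^n/2$ and all variables are at distance at least $\eta$ from the endpoints. It may be chosen so that $\int(1-\psi)\lesssim\Lambda^C\eta^\epsilon$ and $|\ell\,\partial_{t_j}\psi|\lesssim(\Lambda/\eta)^C$.

On the support of $\psi$ write $Y=\sum y_be_b$, and let $\mathbf V=\sum y_b\,\ell\,\partial_{t_h}$, where $h$ is the index belonging to $e_b$. Then $d\Gamma(\mathbf V)$ is the left invariant field $Y$. By Cramer's rule, $|\operatorname{div}(\psi\mathbf V)|\lesssim(\Lambda/\eta)^C$. For a test function $\phi$ on $G$,
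\[
\Big|\int(Y\phi)(\Gamma)\,\psi\Big|=\Big|\int\phi(\Gamma)\operatorname{div}(\psi\mathbf V)\Big|\lesssim(\Lambda/\eta)^C\|\phi\|_\infty .
\]
Apply this to the right translates of $\phi$ along $\exp(\R Y)$ and integrate. With $g=\exp uY$, we obtain
\[
\|(\mu^*\mu)^M(g-1)\|_1\lesssim\Lambda^C\eta^\epsilon+|u|(\Lambda/\eta)^C .
\]
For $\eta$ a small power of $|u|$, this is $O(\Lambda^C|u|^\epsilon)$. Finally, the spectral theorem and H\"older's inequality give
\[
\|\mu(g-1)\|^2\le2\|\mu^*\mu(g-1)\|\lesssim\|(\mu^*\mu)^M(g-1)\|^{1/M}.\qedhere
\]
\end{proof}

\section{Estimates for model curves}\label{SecEst}
Let $\gamma$ be a model curve. In terms of finitely many distinct monomials $m_i$ we may expand
\begin{equation}\label{EqExpand}
\Ad\big(\gamma(t')^{-1}\gamma(t)\big)=\sum m_i(t')m_j(t)B_{ij},\qquad W(t)=\sum m_i(t)W_i .
\end{equation}
The $B_{ij}$ generate the algebra $\sA$ of Lemma \ref{LemGen}.

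Grade $\gh$ by pairs $(a,R)$, giving $V_\beta$ the degree $(a_\beta,R_\beta)$ and the Lie algebra of $L$ the degree $0$. The operator in \eqref{EqExpand} equals $\Ad n(t')^{-1}\Ad(l(t')^{-1}l(t))\Ad n(t)$. The middle factor preserves degrees and contributes only terms $e^{\sigma(t)-\sigma(t')}$ times trigonometric sums. Hence:
\begin{equation}\label{EqGrade}
B_{ij}\text{ raises degrees by }(a_i+a_j,R_i+R_j),\text{ and }W_i\text{ has $R$-degree }R_i .
\end{equation}
Here $a_i$ and $R_i$ are the power and exponent of $m_i$.

\subsection{Windows}
Let $\tau_J$ be the automorphism which multiplies $V_\beta$ by $e^{R_\beta(t_J)}$.

\begin{prop}\label{PropWindow}
For every window $J$ and every $Y\in\fg_\gamma$ we have $\rho_{\mu_J}(\tau_J\exp Y)\lesssim N^C|Y|^\epsilon$.
\end{prop}
\begin{proof}
By \eqref{EqGrade}, the curve $u\mapsto\tau_J^{-1}\gamma(t_J+|J|u)$ satisfies \eqref{EqHyp} with $\ell=1$, the functions $m_i^J$, the same $B_{ij}$, and the vectors $|J|W_i$. By Lemma \ref{LemGen}, $\Omega$ contains the ball of radius $C^{-1}|J|$ in $\fg_\gamma$. Apply Lemma \ref{LemReg}(a) and Theorem \ref{ThmGen}.
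\end{proof}

\subsection{Expansion and contraction}
Suppose that all $R_\beta=0$. Let $I\subseteq U$ be the normal subgroup generated by the $V_\beta$ with $\sigma_\beta\ne0$. We say that $x\in U$ has \emph{polynomial size} if $|\log x|\le N^B$ for a fixed $B$. Implicit constants may depend on $B$. The next result is a quantitative form of the Mautner phenomenon.

\begin{prop}\label{PropHyp}
If $g\in I$ has polynomial size, then $\rho_{\mu_N}(g)\lesssim N^{-1/3}$.
\end{prop}
\begin{proof}
Let $\alpha_t$ be the automorphism multiplying $V_\beta$ by $e^{\sigma_\beta(t)}$. It decomposes $\fu$ as $\bigoplus\fu_\sigma$, with $\alpha_t=e^{\sigma(t)}$ on $\fu_\sigma$. For $t\in[N,2N]$, the operator $\alpha_t^{-1}\Ad\gamma(t)$ on $\fu$ and its inverse are $O(N^C)$.

The subalgebra generated by the $\fu_\sigma$, $\sigma\ne0$, is normalized by $\fu_0$, so it is the Lie algebra of $I$. By taking commutators and working down the lower central series, we can write each $x\in I$ of polynomial size as a product of boundedly many factors $e^Z$ of polynomial size, with $Z\in\fu_\sigma$, $\sigma\ne0$.

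Let $\psi$ be a smooth probability density on $I$ at scale $N^{-C_0}$, and put $\omega_t=\gamma(t)\psi$. Here $\tau_J$ is the identity, so Proposition \ref{PropWindow} gives $\|\mu_N-\avg\omega_t\,dt\|\lesssim N^{-1}$ for $C_0$ large. We claim that
\begin{equation}\label{EqClaim}
\Big\|\avg(\alpha_t(x)-1)\,\omega_t\,dt\Big\|\lesssim N^{-1/3}\qquad\text{for $x\in I$ of polynomial size.}
\end{equation}
By telescoping the product for $x$, it suffices to bound the average of $(\alpha_t(e^Z)-1)\alpha_t(y)\omega_t$, with $Z$ as above and $y\in I$ of polynomial size. Let $p_t$ be the average of $\alpha_t(e^{uZ})$ over $|u|\le N^{-C_1}$. We have $\alpha_t(e^{uZ})\alpha_t(y)\gamma(t)=\alpha_t(y)\gamma(t)z$, where $z\in I$ and $|\log z|\le N^C|u|$. As $\psi$ is smooth, $\|(p_t-1)\alpha_t(y)\omega_t\|_1\lesssim N^{-1}$ for $C_1$ large. We may therefore insert $p_t$. The operator $(\alpha_t(e^Z)-1)p_t$ is a function of the self-adjoint generator of $e^{\R Z}$, and it satisfies the hypothesis of Lemma \ref{LemBand} with $S=\sigma$. This proves \eqref{EqClaim}.

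Now let $\Psi$ be a smooth probability density on $I$, dilated by $N^{C_2}$ using the standard grading of $\fu$. Averaging \eqref{EqClaim} over $x$ gives
\[
\Big\|\mu_N-\avg\alpha_t(\Psi)\,\omega_t\,dt\Big\|\lesssim N^{-1/3}.
\]
For $y$ in the support of $\psi$ we have $\gamma(t)yg=\alpha_t(z)\gamma(t)$, where $z\in I$ has polynomial size independently of $C_2$. For $C_2$ large, $\|\Psi z-\Psi\|_1\lesssim N^{-1}$. So both $\alpha_t(\Psi)\omega_tg$ and $\alpha_t(\Psi)\omega_t$ are within $O(N^{-1})$ of $\alpha_t(\Psi)\gamma(t)$ in total variation. The proposition follows.
\end{proof}

\subsection{Oscillation}
Suppose now that all $R_\beta$ and $\sigma_\beta$ vanish. Let $\delta_r$ multiply $V_\beta$ by $r^{a_\beta}$, and let $E$ be the connected normal subgroup of $\Gh$ generated by $K$ and $V'$. Put $\gamma_N(u)=\delta_N^{-1}\gamma(Nu)$. For a real polynomial $P$ of degree at most $\kappa$, put $\mu_{N,P}=\int_1^2e^{iP(u)}\gamma_N(u)\,du$.

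\begin{prop}\label{PropOsc}
For $g\in E$ we have $\rho_{\mu_{N,P}}(g)\lesssim|g|^\epsilon$, uniformly in $N$ and $P$. In particular, $\rho_{\mu_N}(\delta_Ng)\lesssim|g|^\epsilon$.
\end{prop}
\begin{proof}
We assign \emph{speeds} as follows. The speed of $D_a$ is $a$. The speed of a simple factor of $\fk$ is the least integer $\nu\ge1$ such that the component of $k^{-1}k'$ in that factor is $O(t^{\nu-1})$. The speed of the module $V_\beta$ is the largest speed of a $D_a$ or simple factor acting nontrivially on it, and is $0$ if there is none. The speed of the letter $\beta$ is the larger of the speed of $V_\beta$ and $\deg\varphi_\beta$, where $\deg0=0$. By (I), non-core letters have positive speed.

We induct on the largest speed $\nu$ of a letter or simple factor. If $\nu=0$, then $E$ is trivial. Otherwise call a letter, module, or simple factor \emph{fast} if its speed is $\nu$. Let $\fk_f$ be the sum of the fast factors, and let $\fj_\fu$ be the ideal of $\fu$ generated by the $V_\beta$ of the fast letters. Then $\fj=\fk_f\oplus\fj_\fu$ is an ideal of $\gh$, with group $\mathcal J$. By Remark \ref{RmkGrowth}, the phases in \eqref{EqExpand} have degree at most $\nu$, and modulo $\fj$ they have degree less than $\nu$.

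\emph{Step 1: the estimate holds for $g\in\mathcal J$.} We apply Theorem \ref{ThmGen} to the curve $(\gamma_N(u),P(u))$ in $\Gh\times\R$, with $\ell=N^{-\nu}$. This suffices, since we may then use the tensor product of the regular representation of $\Gh$ with the character $e^{ix}$. We include $1,t,\dots,t^{\kappa-1}$ among the $m_i$. By \eqref{EqGrade} and Lemma \ref{LemReg}(b), \eqref{EqHyp} holds with the $(\ell,C)$-regular functions $m_i^N$, the same $B_{ij}$ extended to $\gh\oplus\R$, and certain vectors $W_i(N)$.

The $D_a$ with $a>\nu$ are central. Apart from these, the component of $W(t)$ of $a$-degree $b$ involves only powers at most $b+\nu-1$. Hence
\[
W_i(N)=W_i^0+O(1/N)+\text{a central vector},
\]
where $W_i^0$ collects the terms of power exactly $b+\nu-1$. If the phase of $m_i$ has degree $\nu$, the central vector is absent and $W_i(N)\in\fj$.

Let $\fj^0\subseteq\fj$ be the ideal of $\gh$ generated by all the $[W_i^0,\fj]$, together with those $W_i^0$ for which the phase of $m_i$ has degree $\nu$. Since $\ad\gh\subseteq\sA$, each vector of a fixed basis of $\fj^0$ is within $O(1/N)$ of a vector in $\fj\cap C\Omega$. We will show that $\fj^0=\fj$. For large $N$, the unit ball of $\fj$ then lies in $C\Omega$, and Step 1 follows.

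For each fast simple factor, some $W_i^0$ has a nonzero component in it. So $\fj^0+\fj_\fu$ contains $\fk_f$. The image of the semisimple algebra $\fk_f$ in $\gh/\fj^0$ thus lies in a nilpotent subalgebra, and hence $\fk_f\subseteq\fj^0$.

We now work in $\fj$ modulo $\fj^0+[\fu,\fj_\fu]$, noting that $[\fu,\fj_\fu]=\fj_\fu\cap[\fu,\fu]$. Let $V_\beta$ be a fast module. If $\fk_f$ acts nontrivially on it, then $V_\beta\equiv0$. Otherwise $D_\nu$ acts invertibly on it. For $m_i=t^{\nu-1}$, the component of $W_i^0$ in the Lie algebra of $L$ lies in $\nu D_\nu+\fk_f$, so again $V_\beta\equiv0$.

The remaining fast letters have slower modules and $\deg\varphi_\beta=\nu$. Fix such a monomial, say $w=t^a\cos\varphi$; the case of a sine is the same. For $m_i=t^{a+\nu-1}\sin\varphi$, the vector $W_i^0$ is congruent to a nonzero multiple of $\sum Y_\beta$, summed over the remaining letters with $w_\beta=w$. By (I), no nonzero $L$-map from the sum of these $V_\beta$ to an irreducible module annihilates $\sum Y_\beta$. This vector therefore generates the sum as an $L$-module, and all these $V_\beta$ are congruent to $0$. We have shown that $\fj=\fj^0+[\fu,\fj_\fu]$. By nilpotency, $\fj=\fj^0$.

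\emph{Step 2: the other directions.} Deleting the fast letters and the fast simple factors gives a model of smaller speed, whose objects we mark with a bar. We have
\[
\gamma_N(u)=\bar\gamma_N(u)\,\Gamma(u,\theta(Nu)),
\]
where $\Gamma:\R\times\T^r\to\mathcal J$ is smooth and independent of $N$.

Let $\psi$ be a smooth probability density on $\mathcal J$ at scale $\eta$. By Step 1, $\|\mu_{N,P}\psi-\mu_{N,P}\|\lesssim\eta^\epsilon$. Cut off $\Gamma(u,\theta)\psi$ smoothly to a neighborhood of $1\le u\le2$, and expand it in a Fourier series in $(u,\theta)$. This gives
\[
\mu_{N,P}\,\psi=\sum_n\bar\mu_{N,P_n}\psi_n,\qquad\sum_n\|\psi_n\|_{C^1}\lesssim\eta^{-C}.
\]
Here the $P_n$ are polynomials of degree at most $\kappa$, and the $\psi_n$ are functions supported in a fixed compact subset of $\mathcal J$. For $g\in\bar E$ near the identity,
\[
\bar\mu\psi_ng-\bar\mu\psi_n=(\bar\mu g-\bar\mu)\,g^{-1}\psi_ng+\bar\mu\,(g^{-1}\psi_ng-\psi_n).
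\]
Because $\mathcal J$ is normal, $\|g^{-1}\psi_ng-\psi_n\|_1\lesssim|g|\,\|\psi_n\|_{C^1}$. With the inductive hypothesis we obtain $\rho_{\mu_{N,P}}(g)\lesssim\eta^\epsilon+\eta^{-C}|g|^\epsilon$, and we take $\eta$ to be a small power of $|g|$. Finally, every $g\in E$ near the identity is a product of elements of $\mathcal J$ and $\bar E$ of size $O(|g|)$.
\end{proof}

\subsection{The core}
The $H_a$ generate a free nilpotent subgroup $H\subseteq G_\gamma$, with dilations $\delta_rH_a=r^aH_a$. The curve $h(t)=\prod_a\exp(t^aH_a)$ satisfies $h(Nu)=\delta_Nh(u)$. The logarithmic derivatives of $h$ and $h^{-1}$ each generate the Lie algebra of $H$. Let $\mu_N^h$ be the distribution of $h$ on $[N,2N]$. Theorem \ref{ThmGen}, applied to $h^{\pm1}$ on $[1,2]$, gives the following estimate, which goes back to \cite{Chr,RS}:
\begin{equation}\label{EqCore}
\|\mu^h_N(\delta_Ng-1)\|+\|(\delta_Ng-1)\mu_N^h\|\lesssim|g|^\epsilon,\qquad g\in H .
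\end{equation}

\section{Maximal estimates}\label{SecMax}
\subsection{Deleting letters}
\begin{lemma}\label{LemDil}
Let $\gamma(t)=\gamma_1(t)e(t)$, where $\gamma_1$ is good and $e(t)$ lies in a closed simply connected nilpotent subgroup $E_1$ with dilations $\delta_r$. Suppose that $\delta_N^{-1}e(t)$, $t\in[N,2N]$, stays in a fixed compact set $Q$, and that $\rho_{\mu_N}(\delta_Ng)\lesssim|g|^\epsilon$ for $g\in E_1$. Then $\gamma$ is good.
\end{lemma}
\begin{proof}
Fix $c\in[1,2)$, and put $N_j=c2^j$ and $T_j=A_{N_j}$ for large $j$. Let $\phi\in C_0^\infty(E_1)$ be a probability density. For $j\in\mathbb Z$ put $P_j=\pi(\delta_{N_j*}\phi)$ and $\Delta_j=P_{j-1}-P_j$. Then $f=P_jf+\sum_{i\ge0}\Delta_{j-i}f$. We write $A^1_N$ for the averages along $\gamma_1$ and $M^1$ for their maximal operator.

\emph{The main term.} For $x\in Q$, $|\pi(\delta_{N_j}x)P_jf|\lesssim M_{E_1}f$, where $M_{E_1}$ is the maximal operator of $E_1$. Hence $\sup_j|T_jP_jf|\lesssim M^1M_{E_1}f$.

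Let $f^\dagger$ be the mean ergodic projection of $f$ onto the $E_1$-invariant functions, and put
\[
f_j=\sup_{i\ge j}\,\sup_{x\in Q}|\pi(\delta_{N_i}x)P_if-f^\dagger|.
\]
Then $f_j\to0$ almost everywhere and in $L^p$. This is clear for invariant $f$, and for $f=(\pi(g)-1)f'$ with $f'$ bounded. It follows in general from density and the bound for $M_{E_1}$. Since $\limsup_i|T_iP_if-A^1_{N_i}f^\dagger|\le M^1f_j$ for every $j$, the sequence $T_iP_if$ converges almost everywhere to $\lim_NA_N^1f^\dagger$. This limit does not depend on $c$.

\emph{The error.} Put $S_if=(\sum_j|T_j\Delta_{j-i}f|^2)^{1/2}$. On $L^2$, the hypothesis gives $\|T_j\Delta_{j-i}\|\lesssim2^{-\epsilon i}$, and we also have $\|\Delta_j\Delta_{j'}^*\|\lesssim2^{-\epsilon|j-j'|}$. Schur's test for the matrix $(T_j\Delta_{j-i}\Delta_{j'-i}^*T_{j'}^*)_{j,j'}$ gives $\|S_if\|_2\lesssim2^{-\epsilon i}\|f\|_2$. Thus $T_j(1-P_j)f\to0$ almost everywhere for $f\in L^2$, and $\sup_j|T_jf|$ is bounded on $L^p$ for $p\ge2$.

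For $p<2$ we use the iteration of Nagel, Stein, and Wainger \cite{NSW}. Suppose $\sup_j|T_jf|$ is bounded on $L^p$, where $p\le2$. By positivity, $(f_j)\mapsto(T_jf_j)$ is bounded on $L^p(\ell^\infty)$. It is also bounded on $L^1(\ell^1)$, and hence on $L^q(\ell^2)$ for $q=2p/(p+1)$. By the square function estimate, the $S_i$ are uniformly bounded on $L^q$. By interpolation, their norms on $L^{q'}$ decay geometrically for $q<q'\le2$. So the maximal inequality holds for all exponents greater than $2p/(p+1)$. Iterating, we reach every $p>1$.
\end{proof}

\begin{lemma}\label{LemExp}
Let $\gamma(t)=\gamma_1(t)\exp(w(t)Y)$ be a model curve whose last letter has exponent $R\ne0$. If $\gamma_1$ is good, so is $\gamma$.
\end{lemma}
\begin{proof}
Let $P_r$ be the average of $\pi(e^{uY})$ over $|u|\le r$. For a window $J$ put $r_J=N^{-C_0}e^{R(t_J)}$ and $b_J=(2N)^\kappa e^{R(t_J)}$. By Proposition \ref{PropWindow}, $\|\pi(\mu_J)(1-P_{r_J})\|_{2\to2}\lesssim N^{-1}$ for $C_0$ large. The operator $P_{r_J}(1-P_{b_J})$ is a function of the generator of the flow $\pi(e^{uY})$. It satisfies the hypothesis of Lemma \ref{LemBand} for $t\in J$, with $S=R$.

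Hence the average over $J$ of $\pi(\mu_J)(1-P_{b_J})$ has norm $O(N^{-1/3})$ on $L^2$. By interpolation with the trivial bounds, it has norm $O(N^{-\epsilon})$ on $L^p$. These norms are summable over $N=c2^j$. It remains to treat
\[
\avg\pi(\gamma_1(t))f_t\,dt,\qquad f_t=\pi(e^{w(t)Y})P_{b_J}f\quad(t\in J).
\]
Since $|w(t)|\lesssim b_J$, $f_t$ is an average of $f$ along the flow over an interval of length $2b_J$ contained in $[-Cb_J,Cb_J]$. So $|f_t|$ is dominated by the maximal function of the flow. As $N\to\infty$, the $b_J$ tend uniformly to $0$ or to $\infty$. By the theorems of Wiener and Birkhoff, $f_t$ therefore converges almost everywhere, uniformly in $t\in[N,2N]$. We conclude as for the main term in Lemma \ref{LemDil}.
\end{proof}

\subsection{Bounded oscillation}
By \eqref{EqCore} and Lemma \ref{LemDil} with $\gamma_1\equiv1$, the curve $h$ is good.

\begin{prop}\label{PropBounded}
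A model curve is good if $a_\beta=0$ and $R_\beta=\sigma_\beta=0$ for all its non-core letters.
\end{prop}
\begin{proof}
Let $B$ be the subgroup generated by $K$ and $V'$. Then $\gamma(t)=h(t)\,b(\theta(t))$ for a smooth map $b:\T^r\to B$. The automorphisms $\delta_N$ fix $B$, so Proposition \ref{PropOsc} gives
\begin{equation}\label{EqB}
\rho_{\mu_N}(g)\lesssim|g|^\epsilon,\qquad g\in B .
\end{equation}
Let $\chi:H\to\T^r$ be the homomorphism which sends $\exp(uH_a)$ to $u$ times the coefficient of $t^a$ in $\theta$. Then $\chi(h(t))=\theta(t)$. For functions $F:\T^r\to L^p(\sX)$ put
\[
(\Pi(g)F)(\theta)=\pi(g)F(\theta+\chi(g)),\qquad\sT_j=\Pi(\mu^h_{2^j}).
\]
This comes from a measure preserving action of $H$ on $\sX\times\T^r$.

Let $\phi_n$, $n\ge0$, be smooth probability densities on $B$ at scale $2^{-n}$. Put $\Delta_0=\pi(\phi_0)$ and $\Delta_n=\pi(\phi_n-\phi_{n-1})$, so that $f=\sum\Delta_nf$.

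\emph{Convergence for a dense class.} Let $f=\pi(\phi_n)f'$ with $f'\in L^p\cap L^\infty$. Then $\theta\mapsto\pi(b(\theta))f$ is smooth with values in $L^p\cap L^\infty$. Its Fourier series $\sum e^{im\cdot\theta}F_m$ converges absolutely there, and
\[
A_Nf=\sum_m\avg e^{im\cdot\theta(t)}\pi(h(t))F_m\,dt .
\]
Each term converges almost everywhere, because $h$ is good for the action $\Pi$. Hence $A_Nf$ converges almost everywhere.

\emph{The maximal inequality.} Let $\|f\|_p=1$. It suffices to show that
\begin{equation}\label{EqGoal}
\Big\|\sup_j|A_{2^j}\Delta_nf|\Big\|_p\lesssim(n+1)^22^{-\epsilon n},
\end{equation}
the supremum being over large $j$. Fix $n$ and put $F(\theta)=\pi(b(\theta))\Delta_nf$, so that $A_{2^j}\Delta_nf=(\sT_jF)(0)$. By \eqref{EqB} and interpolation,
\begin{equation}\label{EqSingle}
\|(\sT_jF)(0)\|_p\lesssim2^{-\epsilon n}.
\end{equation}
We have $\|F(\theta)\|_p\le2$. Moreover, $F(\theta)$ is given by a smooth kernel supported in a fixed compact subset of $B$. Hence, pointwise on $\sX$,
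\begin{equation}\label{EqLip}
|F(\theta)-F(\theta')|\le\Lambda|\theta-\theta'|f^*,\qquad\Lambda=2^{C(n+1)},\quad\|f^*\|_p\lesssim1 .
\end{equation}
Each $\sT_iF$ has the same two properties, with another $f^*$.

Let $Q_i=\{\prod_a\exp(x_aH_a):|x_a|\le2^{ia}\}$. For $g\in Q_i$ and $j\ge i$, \eqref{EqCore} and interpolation show that $(\Pi(g)-1)\sT_j$ and $\sT_j(\Pi(g)-1)$ have norm $O(2^{-\epsilon(j-i)})$ on $L^p(\sX\times\T^r)$. A bounded, $O(\Lambda)$-Lipschitz map $\T^r\to L^p(\sX)$ whose $L^p$ norm is at most $\zeta\lesssim1$ has supremum $O(\Lambda\zeta^{1/(r+1)})$. Therefore, if $F'$ is $F$ or one of the $\sT_{i'}F$,
\begin{equation}\label{EqInv}
\|((\Pi(g)-1)\sT_jF')(0)\|_p+\|(\sT_j(\Pi(g)-1)F')(0)\|_p\lesssim\Lambda2^{-\epsilon(j-i)},\qquad g\in Q_i,\ j\ge i .
\end{equation}
Choose an integer $M=O(n+1)$ with $\Lambda2^{-\epsilon M}\le2^{-n}$, and put $\eta=2^{-n}/\Lambda$.

The sets $\Theta_i=\chi(Q_i)$ are symmetric and increasing, and $\Theta_i+\Theta_i\subseteq\Theta_{i+1}$. Let $S_i$ be the $\eta$-neighborhood of $\Theta_i$. The measures $|S_i|$ increase and lie between $C^{-1}\eta^r$ and $1$. So the indices split into $O(n+1)$ intervals, on each of which $|S_i|$ varies by a factor less than $2$.

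Let $[i_0,i_1]$ be one of these intervals, truncated if it is infinite, and let $\mathcal R=[i_0+2M+2,\,i_1-3]$. The $O(n+1)$ indices of $[i_0,i_1]$ outside $\mathcal R$ are handled by \eqref{EqSingle}. Thus \eqref{EqGoal} will follow once we show, for $\mathcal R$ nonempty, that
\begin{equation}\label{EqRange}
\Big\|\sup_{j\in\mathcal R}|(\sT_jF)(0)|\Big\|_p\lesssim2^{-\epsilon n}.
\end{equation}

Put $i=i_0+M+1$ and $F'=\sT_iF$. We first claim that
\begin{equation}\label{EqTube}
\|F'(\theta)\|_p\lesssim2^{-\epsilon n}\qquad\text{for }\theta\in S_{i_1-1}.
\end{equation}
If $\theta\in\Theta_{i_1-1}$, then $S_{i_0}$ and $\theta+S_{i_0}$ both lie in $S_{i_1}$. They must intersect, since $|S_{i_1}|<2|S_{i_0}|$. Hence every point of $S_{i_1-1}$ is within $3\eta$ of $\chi(g)$ for some $g\in Q_{i_0+1}$. For such $g$, \eqref{EqInv} gives $\|\pi(g)F'(\chi(g))-F'(0)\|_p\lesssim2^{-n}$. Now \eqref{EqTube} follows from \eqref{EqSingle} and \eqref{EqLip}.

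Next, $\mu^h_{2^i}$ is supported in $Q_{i+1}$, so \eqref{EqInv} gives $\sum_{j\in\mathcal R}\|(\sT_jF'-\sT_jF)(0)\|_p\lesssim2^{-n}$. It therefore suffices to bound $v(0)$, where
\[
v(\theta)=\Big\|\sup_{j\in\mathcal R}|(\sT_jF')(\theta)|\Big\|_p .
\]
Summing \eqref{EqInv} over $j\in\mathcal R$ gives $v(\chi(g))\ge v(0)-C2^{-n}$ for $g\in Q_{i_0}$. By \eqref{EqLip} and the maximal inequality for $h$ on $\sX$, $v$ is $O(\Lambda)$-Lipschitz. Hence $v\ge v(0)-C2^{-n}$ on all of $S_{i_0}$.

On the other hand, for $\theta\in S_{i_0}$ and $j\in\mathcal R$, $(\sT_jF')(\theta)$ involves only the values of $F'$ on $S_{i_1-1}$. Apply the maximal inequality for $h$ on $\sX\times\T^r$ to $F'1_{S_{i_1-1}}$, and use \eqref{EqTube}. This gives
\[
\int_{S_{i_0}}v^p\lesssim|S_{i_1}|\,2^{-\epsilon np}\le2|S_{i_0}|\,2^{-\epsilon np}.
\]
So $v(0)\lesssim2^{-\epsilon n}$, which proves \eqref{EqRange}.
\end{proof}

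\section{Completion of the proof}\label{SecProof}
We now prove Theorem \ref{ThmModel}. The letters with $R_\beta\ne0$ come last, so by repeated use of Lemma \ref{LemExp} we may assume there are none.

Let $\gamma_1$ be obtained by deleting the letters with $\sigma_\beta\ne0$. Then $\gamma=\gamma_1e$, where $e(t)$ lies in the subgroup $I$ of Proposition \ref{PropHyp}. Give $I$ the dilations $\delta_r$ which multiply every $V_\beta$ by $r^\kappa$. Then $\delta_N^{-1}e(t)$ is bounded for $t\in[N,2N]$. For $g\in I$ with $|g|\le1$, Propositions \ref{PropWindow} and \ref{PropHyp} give
\[
\rho_{\mu_N}(\delta_Ng)\lesssim\min\{N^C|g|^\epsilon,\,N^{-1/3}\}\lesssim|g|^{\epsilon'}.
\]
By Lemma \ref{LemDil} we may therefore assume that all $\sigma_\beta=0$.

Now let $\gamma_1$ be obtained by deleting the non-core letters with $a_\beta\ge1$. Then $\gamma=\gamma_1e$, where $e(t)$ lies in the normal subgroup $E_1$ of $U$ generated by their $V_\beta$. The automorphisms $\delta_r$ of Proposition \ref{PropOsc} are dilations of $E_1$, and $\delta_N^{-1}e(t)$ is bounded. Since $E_1\subseteq E$, that proposition supplies the remaining hypothesis of Lemma \ref{LemDil}. Finally, $\gamma_1$ is good by Proposition \ref{PropBounded}. This completes the proof of Theorem \ref{ThmModel}, and hence of Theorem \ref{ThmMain}. \qed

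\section{Examples}\label{SecEx}
\subsection{Curves in $\R^n$}
Let $\gamma:\R\to\R^n$ have exponential polynomial coordinates. Up to a translation, it is a homomorphic image of a model curve with $K$ trivial, $s=1$, and trivial modules. Hence
\[
f\mapsto\sup_{T\ge1}\frac1T\int_0^T|f(x+\gamma(t))|\,dt
\]
is bounded on $L^p(\R^n)$ for $p>1$. The ergodic averages along $\gamma$ converge almost everywhere, on $L^p$ with $1<p<\infty$, for every measure preserving action of $\R^n$. This covers the curve of Section \ref{SecSpecial} for every $\alpha$.

\subsection{Two flows}
Let $S^t$ and $T^t$ be one-parameter subgroups of the affine group of the line, of the group Sol, or of $SO(3)$. In every measure preserving action, $\frac1N\int_0^Nf(S^tT^tx)\,dt$ converges almost everywhere for $f\in L^p$, $1<p<\infty$. By contrast, the lattices in Sol have exponential growth, so by \cite{BL} the discrete statement is false for them.

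\subsection{How the conclusion can fail}
It is not enough that the flows generate a solvable group; that they lie in a finite dimensional Lie group is essential. On $\R\times\T$, let
\[
S^t(x,z)=(x-t,z),\qquad T^t(x,z)=(x+t,\ z+\phi(x+t)-\phi(x)),
\]
where $\phi$ is smooth. These flows preserve Lebesgue measure and generate a metabelian group. For $f(x,z)=1_{[0,1]}(x)e^{iz}$,
\[
\frac1N\int_0^Nf(S^tT^t(x,z))\,dt=f(x,z)\,e^{-i\phi(x)}\,\frac1N\int_0^Ne^{i\phi(x+t)}\,dt .
\]
If $\phi$ is alternately $0$ and $\pi$ on intervals of rapidly increasing length, this diverges at every point of the support of $f$.

\begin{thebibliography}{99}
\bibitem{Aus} T. Austin, \emph{Equidistribution of joinings under off-diagonal polynomial flows of nilpotent Lie groups}, Ergodic Theory Dynam. Systems \textbf{35} (2015); arXiv:1105.5612.
\bibitem{BL} V. Bergelson and A. Leibman, \emph{Failure of the Roth theorem for solvable groups of exponential growth}, Ergodic Theory Dynam. Systems \textbf{24} (2004), 45--53.
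\bibitem{Bou} J. Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. IH\'ES \textbf{69} (1989), 5--45.
\bibitem{Chr} M. Christ, \emph{Hilbert transforms along curves. I. Nilpotent groups}, Ann. of Math. \textbf{122} (1985), 575--596.
\bibitem{CNSW} M. Christ, A. Nagel, E. M. Stein, and S. Wainger, \emph{Singular and maximal Radon transforms: analysis and geometry}, Ann. of Math. \textbf{150} (1999), 489--577.
\bibitem{CW} R. R. Coifman and G. Weiss, \emph{Transference methods in analysis}, CBMS Regional Conf. Ser. 31, Amer. Math. Soc., 1977.
\bibitem{FS} G. B. Folland and E. M. Stein, \emph{Hardy spaces on homogeneous groups}, Princeton Univ. Press, 1982.
\bibitem{IMMS} A. D. Ionescu, \'A. Magyar, M. Mirek, and T. Z. Szarek, \emph{Polynomial averages and pointwise ergodic theorems on nilpotent groups}, Invent. Math. \textbf{231} (2023); arXiv:2112.03322.
\bibitem{Liu} Z. Liu, \emph{Norm convergence of generalized polynomial ergodic averages}, arXiv:2612.02228.
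\bibitem{Mos} G. D. Mostow, \emph{Fully reducible subgroups of algebraic groups}, Amer. J. Math. \textbf{78} (1956), 200--221.
\bibitem{NSW} A. Nagel, E. M. Stein, and S. Wainger, \emph{Differentiation in lacunary directions}, Proc. Nat. Acad. Sci. U.S.A. \textbf{75} (1978), 1060--1062.
\bibitem{Naz} F. L. Nazarov, \emph{Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type}, St. Petersburg Math. J. \textbf{5} (1994), 663--717.
\bibitem{Ann} \emph{Nilpotent polynomial Radon averages and pointwise ergodic theorems}, research announcement, arXiv:2612.30203.
\bibitem{RS} F. Ricci and E. M. Stein, \emph{Harmonic analysis on nilpotent groups and singular integrals. II. Singular kernels supported on submanifolds}, J. Funct. Anal. \textbf{78} (1988), 56--84.
\bibitem{Shah} N. A. Shah, \emph{Limit distributions of polynomial trajectories on homogeneous spaces}, Duke Math. J. \textbf{75} (1994), 711--732.
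\bibitem{Song} H. Song, \emph{Pointwise ergodic theorems on nilpotent groups of arbitrary step}, arXiv:2612.34171.
\bibitem{SW} E. M. Stein and S. Wainger, \emph{Problems in harmonic analysis related to curvature}, Bull. Amer. Math. Soc. \textbf{84} (1978), 1239--1295.
\bibitem{Str} B. Street, \emph{Multi-parameter singular Radon transforms I: the $L^2$ theory}, J. Anal. Math. \textbf{116} (2012), 83--162.
\end{thebibliography}
\end{document}
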